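# Coexistence on a single resource for competing contact processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two populations on $\mathbb Z^d$ which compete for vacant sites and share the same dispersal kernel. This model, the multitype contact process, has a single resource and was expected to obey the competitive exclusion principle. We prove that the two types can coexist in a stationary regime, for an open set of birth and death rates. When dispersal mixes a short and a long range, this happens in every dimension, for any two distinct death rates and around any reproduction number $\lambda\ge2$. It also happens for nearest neighbour dispersal in high dimension. The proofs compute the invasion number of a rare type and a reproductive value which depends on the surrounding population.

## 1. Introduction

The fate of a trait is decided by the long term progeny of the individuals who carry it. For branching processes this progeny is measured by an eigenfunction, the reproductive value. Bansaye [2] extended spine constructions to interacting populations by letting this function depend on the state of the population. One aim there is to understand the distribution of traits under competition, and the function becomes hard to compute as soon as there are several types. We take up the first question about that distribution: can two traits be maintained when they compete for one resource?

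We work with the multitype contact process of Neuhauser [20]. Each site of $\mathbb Z^d$ holds at most one individual. An individual of type $i\in\{1,2\}$ dies at rate $\delta_i$ and produces offspring at rate $\delta_i\lambda_i$. An offspring is displaced according to a kernel $p$, the same for both types, and survives only if it lands on a vacant site. In the mean field equations, the type with the larger reproduction number $\lambda_i$ eliminates the other. Neuhauser proved this on $\mathbb Z^d$ when $\delta_1=\delta_2$ and conjectured it in general. The conjecture is Problem 1 in Durrett's Wald lecture [10], where it is presented as an instance of the competitive exclusion principle. We refer to [19] for complete convergence with equal death rates, and to [22] for a sufficient condition of survival with unequal ones.

Coexistence has been obtained by enriching the model, with forest fires and different kernels [4], seasons [5], a patchy geometry [15], or a tree in place of the lattice [7]. In another direction, demographic noise is known to discriminate between types with equal $\lambda_i$ and different $\delta_i$ in finite populations [14, 21].

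We show that no additional ingredient is needed. A difference in death rates alone creates a selection in favour of the rare type, and the two types coexist on an open set of parameters. In particular the conjecture is false, and it cannot be repaired by ranking the types with another index than $\lambda_i$, since on this open set neither type wins. The effect is absent from the mean field equations and from the leading correction due to pairs of sites. It comes from correlations between three sites.

**Example.** On $\mathbb Z^2$, take $\lambda_1=\lambda_2=6$ and $\delta_1=2\delta_2$, so that type 1 is type 2 living twice as fast. Send each offspring to a nearest neighbour with a small probability $\theta$, and uniformly in a large box otherwise. When either type is rare and the other is at equilibrium, the rare type multiplies by a factor $1+c\,\theta^4+o(\theta^4)$ per long range generation, with $c>0$. Both types persist forever, and they still do after any small change of the four rates.

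**Outline of the paper.** Section 2 defines the process, states the two theorems and reduces them to an estimate in a finite box. Section 3 treats mixed dispersal, by approximating a rare type with a branching process of local clusters, in the spirit of [1, 3]. Section 4 treats nearest neighbour dispersal. There we build an almost harmonic reproductive value and derive a reaction diffusion equation. This follows the strategy of [6, 11], but their theorems do not apply, because the selection is of much smaller order than the difference between the types.

We write $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, $k=2d$, and $x\sim y$ for nearest neighbours. For a configuration $\eta$, we set $\chi_i(x)=\mathbf 1_{\{\eta(x)=i\}}$ and $v_x=\mathbf 1_{\{\eta(x)=0\}}$.

## 2. Competing populations and coexistence

### 2.1. Definition of the process

Let $p$ be a symmetric probability on $\mathbb Z^d$ with finite support. The process $(\eta_t)$ takes values in $\{0,1,2\}^{\mathbb Z^d}$, and its transitions at site $x$ are
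$$i\to0\ \text{ at rate }\delta_i,\qquad 0\to i\ \text{ at rate }\delta_i\lambda_i\sum_yp(y-x)\chi_i(y).$$
It is built from Poisson death marks and birth arrows [17]. This construction preserves the order $2<0<1$, see [22]. Adding a birth of type 1, or suppressing a birth of type 2, raises the configuration.

The *fair product law* gives each site the type 1 or 2, independently and with probability $1/2$. We say that the types *coexist* when both of the following hold.

- Starting from the fair product law, $\inf_t\mathbb P(\eta_t(0)=i)>0$ for $i=1,2$.
- There is a translation invariant stationary law under which both types have positive density almost surely.

They *coexist robustly* if they coexist for all $(\delta_1,\delta_2,\lambda_1,\lambda_2)$ in a neighbourhood of the given rates, $p$ being fixed.

### 2.2. Main results

Let $p_{\theta,R}$ be the mixture of the uniform law on the $k$ unit vectors, with weight $\theta$, and of the uniform law on $\Lambda_R$, with weight $1-\theta$. For $\lambda>1$ and $a>0$, set
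$$G_\lambda(a)=\frac{(k-1)(\lambda-1)}{3k^3}\cdot\frac{(a^2-1)\big(\lambda(a-1)-2a\big)}{(\lambda+a)(\lambda+2a)(2\lambda+a)}.$$

**Theorem 1.** *Let $d\ge1$, $\lambda\ge2$ and $a=\delta_1/\delta_2\ne1$. The interval $\big(-G_\lambda(a),G_\lambda(1/a)\big)$ is not empty. Fix $\sigma$ in this interval. For $\theta>0$ small enough, and then $R$ large enough, the types coexist robustly for*
$$p=p_{\theta,R},\qquad \lambda_1=\lambda(1+\sigma\theta^4),\qquad\lambda_2=\lambda .$$

For the second result, let $d\ge3$. Let $N(x,y,z)$ be the probability that three continuous time simple random walks started at $x,y,z$ never meet one another. With $e_1,e_2,e_3$ independent uniform unit vectors and $q=1/k$, set
$$n_0=\mathbb E N(0,e_1,e_2),\quad n_1=\mathbb E N(e_1,e_2,e_3),\quad \Theta=\frac{4q^2n_0-(2+q-2q^2)(n_0-n_1)}{4(1-q)^3}.$$

**Theorem 2.** *Let $d\ge3$ and let $p$ be uniform on the nearest neighbours. If $\Theta>0$, then for $\varepsilon>0$ small enough the types coexist robustly for*
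$$\delta_1=1+\varepsilon,\qquad\delta_2=1,\qquad\lambda_1=\lambda_2=\varepsilon^{-21/10}.$$
*Moreover $\Theta>0$ for all sufficiently large $d$.*

We have not determined the sign of $\Theta$ in low dimension. Nearest neighbour dispersal on $\mathbb Z^2$ remains open, as does coexistence of three or more types.

### 2.3. A block criterion

Both theorems rest on the following version of the block construction [9]. It keeps track of the range of dependence, which will be large in Section 4.

**Lemma 1.** *There is $c_0>0$ with the following property. Suppose that for each $i\in\{1,2\}$ there are a set $\mathcal G$ of configurations, integers $\ell,M\ge1$, a time $T$ and $\pi<c_0/M^2$ such that, with $B=\Lambda_{M\ell/2}$:*

*(a) $\mathcal G$ depends only on the sites of $B$, each of its elements has a type $i$ individual in $B$, and its probability under the fair product law is at least $1-\pi$.*

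*(b) For $\eta_0\in\mathcal G$, there is an event of probability at least $1-\pi$, determined by $\eta_0|_B$ and the marks in $B\times[0,T]$, on which $\eta_T$ belongs to both translates of $\mathcal G$ by $\pm(\ell,0,\dots,0)$, whatever happens outside $B$.*

*Then the types coexist robustly.*

*Proof.* A small change of the rates alters the marks in $B\times[0,T]$ with small probability. So the hypotheses are open, and it suffices to prove coexistence.

Start from the fair product law. For $x+j$ even, call $(x,j)$ *good* if $\eta_{jT}$ lies in the translate of $\mathcal G$ by $(x\ell,0,\dots,0)$. Call it *closed* if it is good and its event (b) fails, or if $j=0$ and it is not good. Take $n$ sites such that those on a common level are more than $M$ apart. Conditioning level by level, they are all closed with probability at most $(2\pi)^n$.

For $X+J$ even, call the large site $(X,J)$ closed if some $(x,j)$ with $|x-XM|\le M$ and $JM\le j<(J+1)M$ is closed. From any finite set $S$ of large sites, we can keep half so that those on a common level are at least 4 apart. Hence all sites of $S$ are closed with probability at most $(6M^2\pi)^{|S|/2}$. The contour argument for oriented percolation [8, §10] uses only a bound of this form. For $c_0$ small, it joins $(0,2J)$ to level 0 by an oriented path without closed large site, with probability at least $3/4$ for every $J$. Goodness propagates along this path. So type $i$ is present in $B$ at each time $2JMT$ with probability at least $3/4$.

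An individual alive at such a time has ancestors at all earlier times. Over a duration $2MT$, they lie within a fixed large distance with probability close to one. Thus there is $K$ such that, at any time, each type is present in $\Lambda_K$ with probability at least $2/3$. By translation invariance this gives the first requirement.

A limit point of the Cesàro averages of the laws of $\eta_t$ is stationary and translation invariant. It gives mass at least $1/3$ to the event that both types are present. The complement of this event is absorbing, so conditioning on the event preserves stationarity. The ergodic theorem gives the positive densities. ∎

## 3. Short and long range dispersal

### 3.1. The local process

When $R$ is large, long range births look locally like immigration. We therefore consider the *local process*, with generator $\mathcal L$ and transitions
$$j\to0\ \text{ at rate }\delta_j,\qquad0\to j\ \text{ at rate }\delta_j\big(b_j+\kappa_jn_j(x)\big),$$
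where $n_j(x)$ counts the nearest neighbours of type $j$. We regard type 2 as the resident and type 1 as the invader.

**Lemma 2.** *For $(b_1,b_2,\kappa_1,\kappa_2)$ non-negative and close to $(0,\lambda-1,0,0)$, the local process has a unique stationary law $\mu$. For each local function $F$, $\mu(F)$ is analytic in these parameters. Its Taylor coefficients of order at most two in $(\kappa_1,\kappa_2)$ are the same as on a large torus.*

*Proof.* Use the one-site functions $f_1=\chi_1$ and $f_2=(\chi_2-1+1/\lambda)/2$. At the base point,
$$\mathcal Lf_1=-\delta_1f_1,\qquad\mathcal Lf_2=-\delta_2\lambda f_2-\tfrac12\delta_2(\lambda-1)f_1.$$
Let $f^A$ be a product of such functions over a finite set of sites. Expand $\mu(\mathcal Lf^A)=0$ in these products, and divide by the sum of the diagonal rates $\delta_1$ and $\delta_2\lambda$ over the factors. We get $\mu(f^A)=\sum_{A'}K(A,A')\mu(f^{A'})$ for $A\neq\varnothing$, with $\mu(f^\varnothing)=1$.

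The matrix $K$ is affine in the parameters, and $\sum_{A'}|K(A,A')|\le3/4$ near the base point. Since $|f^A|\le1$, the solution is given by the Neumann series. This yields uniqueness and analyticity. Only the terms containing a $\kappa_j$ enlarge the support of a product, and they do so by one neighbour. This yields the last claim. ∎

Set $r_j=\mu(\chi_j(0))/b_j$. Since $\mu(\chi_1(0))$ vanishes at $b_1=0$, the function $r_1$ extends analytically to $b_1=0$. We compare $r_1$ and $r_2$ through
$$Z_x=b_2\chi_1(x)-b_1\chi_2(x),\qquad\mu(Z_x)=b_1b_2(r_1-r_2).$$

**Lemma 3.** *Let $\kappa_1=\kappa_2=\kappa$ and $\bar b=(\delta_1b_1+\delta_2b_2)/(\delta_1+\delta_2)$. For $x\sim y$,*
$$\mu(Z_x)=\kappa k\,\mu(v_xZ_y),\qquad(1+\bar b)\,\mu(v_xZ_y)=\kappa\sum_{z\sim x,\ z\ne y}\mu(v_yv_xZ_z).\tag{1}$$

*Proof.* By uniqueness, $\mu$ has the symmetries of the lattice. Stationarity of $\chi_j(x)$ gives $\mu(\chi_j(x))=b_j\mu(v_x)+\kappa k\mu(v_x\chi_j(y))$, which implies the first identity. For $j\in\{1,2\}$ and $l\in\{0,1,2\}$, let
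$$J_{jl}=\mu\Big(\mathbf 1_{\{\eta(y)=l\}}\big[v_x(b_j+\kappa n_j(x))-\chi_j(x)\big]\Big).$$
Stationarity of $\chi_j(x)$ and of $\chi_j(x)\chi_l(y)$ gives $\sum_lJ_{jl}=0$, and $\delta_jJ_{jl}+\delta_lJ_{lj}=0$ for $l\ne0$. Hence $J_{11}=J_{22}=0$, $J_{10}=-J_{12}$ and $J_{20}=-J_{21}$.

Average $J_{12}-J_{21}$ over $y\sim x$. The terms in $n_1n_2$ cancel, leaving $J_{12}-J_{21}=-\mu(v_xZ_y)$. These relations give $b_2J_{10}-b_1J_{20}=\bar b\,\mu(v_xZ_y)$. By definition, the left side also equals $\kappa\sum_z\mu(v_yv_xZ_z)-\mu(v_yZ_x)$. ∎

Thus a fourth order expansion of $r_1-r_2$ only requires a second order computation on three sites.

**Proposition 1.** *Let $\kappa_1=\kappa_2=\kappa$, $b_1=0$, $\nu=1+b_2$ and $a=\delta_1/\delta_2$. Then*
$$r_1-r_2=\frac{(k\kappa)^4}{\nu^5}\,G_\nu(a)+O(\kappa^5).$$

*Proof.* First take $b_1>0$ and work on a large torus. With $b_0=1$, consider the probability
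$$\mu_0(\eta)\ \propto\ \prod_xb_{\eta(x)}\prod_{\{x,y\}:\,x\sim y}\Big(1+\sum_{j=1,2}\frac\kappa{b_j}\chi_j(x)\chi_j(y)\Big).$$
Let $F$ be the product of $Z_z$ and a function of the set of vacant sites. Expand the product over edges. A tree of selected edges has a single type $j$, with weight proportional to $b_j$, so the sum over the type of the component of $z$ vanishes. Hence $\mu_0(F)=O(\kappa^3)$.

Under $\mu_0$, consider the net flow from a configuration $\eta$ with $x$ vacant to the one with type $j$ at $x$. It equals
$$\delta_j\mu_0(\eta)\big[b_j+\kappa n_j-b_j(1+\kappa/b_j)^{n_j}\big]=-\kappa^2\frac{\delta_j}{b_j}\binom{n_j}2\mu_0(\eta)+O(\kappa^3).$$
Let $Q$ be the generator at $\kappa=0$. Its stationary law is a product law, with vacancy probability $\bar v=1/(1+b_1+b_2)$. From $\mu(F)-\mu_0(F)=\int_0^\infty\mu_0(\mathcal Le^{t\mathcal L}F)\,dt$ we obtain
$$\mu(F)=\kappa^2\bar v^3\sum_{\text{paths}}\ \sum_{j=1,2}\delta_jb_j\int_0^\infty\big[e^{tQ}F(j,0,j)-e^{tQ}F(j,j,j)\big]dt+O(\kappa^3).\tag{2}$$
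The first sum runs over unoriented paths of three distinct sites. Their states are displayed, and the other sites are averaged under the product law.

In particular $\mu(F)=O(\kappa^2)$, and then $\mu(v_xZ_z)=O(\kappa^3)$ for $x\sim z$ by (1). For a path $y\sim x\sim z$, put $\tilde v=v-\bar v$ and write
$$v_yv_xZ_z=\bar v\,v_xZ_z+\bar v\,\tilde v_yZ_z+\tilde v_y\tilde v_xZ_z.$$
The functions $\tilde v$ and $Z$ are centred under the product law, so a path contributes to (2) only if it contains every factor. For $\tilde v_yZ_z$, the sites $y,z$ must be the ends of the path. The function then does not depend on the middle site, and the contribution is zero. For the last term only the path $(y,x,z)$ remains.

Let $h_t=e^{tQ}\tilde v$ and $Z^t=e^{tQ}Z$, seen as functions of one site. Since $\partial_th_t(j)=\delta_j(h_t(0)-h_t(j))$,
$$\mu(v_yv_xZ_z)=\kappa^2\bar v^3\sum_{j=1,2}b_j\int_0^\infty h_t(j)\,\partial_th_t(j)\,Z^t(j)\,dt+O(\kappa^3).\tag{3}$$

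By Lemma 2 this expansion holds on $\mathbb Z^d$, and we may divide it by $b_1$ and let $b_1\to0$. Take $\delta_2=1$ and $\delta_1=a$. Write $b=b_2$ and $w_t=\int_0^te^{-a(t-r)-\nu r}dr$. Solving the one-site equations gives, in the limit,
$$\nu h_t(1)=-e^{-at}+abw_t,\qquad\nu h_t(2)=-e^{-\nu t},$$
$$Z^t(1)=be^{-at},\qquad Z^t(2)/b_1=-(e^{-\nu t}+bw_t).$$
We use $\int w_te^{-ct}dt=1/((a+c)(\nu+c))$ and $\int w_t^2e^{-at}dt=2/(3a(\nu+2a)(2\nu+a))$. After division by $b_1b/\nu^2$, the terms $j=1$ and $j=2$ of the sum in (3) are
$$-\frac13-\frac{ab}{3(\nu+2a)}+\frac{a^2b^2}{3(\nu+2a)(2\nu+a)}\qquad\text{and}\qquad\frac13+\frac b{3(2\nu+a)}.$$
They add up to
$$\frac{b\,(a-1)\big(\nu(a-1)-2a\big)}{3(\nu+2a)(2\nu+a)}.$$
Insert this in (1), with $\bar v=1/\nu$ and $1+\bar b=(\nu+a)/(1+a)$. ∎

### 3.2. Invasion numbers

From now on $\kappa_j=\lambda_j\theta/k$, with $\theta$ small and $\lambda_1,\lambda_2$ close to $\lambda$. When type 1 is absent, two copies of the local process can be coupled so that their discrepancies die out exponentially fast, because $k\kappa_2<1$. So for every $b_2=b\ge0$ there is a unique equilibrium. Its density $\rho(b)$ is continuous and non-decreasing in $b$.

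Set $\Phi(b)=\lambda_2(1-\theta)\rho(b)$. At $\theta=0$ we have $\Phi(b)=\lambda_2b/(1+b)$, whose slope at the fixed point $\lambda_2-1$ is less than one. By Lemma 2 and the implicit function theorem, $\Phi$ has a fixed point $b^*=\lambda_2-1+O(\theta)$, analytic in $(\lambda_2,\theta)$. Moreover
$$\Phi(b)<b\qquad\text{for all }b>b^*.\tag{4}$$
Near $b^*$ this follows from $\Phi'<1$. Further away it follows from $\rho(b)\le(b+k\kappa_2)/(1+b+k\kappa_2)$.

The *invasion number* of type 1 is
$$\mathcal R_1=\lambda_1(1-\theta)\,r_1\big|_{b_1=0,\ b_2=b^*},$$
and $\mathcal R_2$ is defined by exchanging the types.

**Corollary 1.** *For $\lambda_1=\lambda(1+\sigma\theta^4)$ and $\lambda_2=\lambda$,*
$$\mathcal R_1=1+\big(G_\lambda(a)+\sigma\big)\theta^4+O(\theta^5),\qquad\mathcal R_2=1+\big(G_\lambda(1/a)-\sigma\big)\theta^4+O(\theta^5).$$
*If $\lambda\ge2$ and $a\ne1$, then $G_\lambda(a)+G_\lambda(1/a)>0$.*

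*Proof.* The fixed point equation reads $\lambda_2(1-\theta)r_2=1$. So Proposition 1 gives the expansions when $\lambda_1=\lambda_2$. The general case follows because $\mathcal R_1$ is analytic in $(\lambda_1,\lambda_2,\theta)$ and equals $\lambda_1/\lambda_2$ at $\theta=0$.

Let $P(a)=(\lambda+a)(\lambda+2a)(2\lambda+a)$. Reducing to a common denominator,
$$G_\lambda(a)+G_\lambda(1/a)=\frac{(k-1)(\lambda-1)^2(a^2-1)^2}{3k^3a^3P(a)P(1/a)}\Big[2(a-1)^2\lambda(\lambda^2-\lambda-1)+a(2\lambda^3+\lambda^2-6\lambda-4)\Big].$$
Both polynomials in $\lambda$ inside the bracket are positive for $\lambda\ge2$. ∎

The bracket is negative for $1<\lambda\le(1+\sqrt5)/2$, so this mechanism does require a lower bound on $\lambda$. We now interpret $\mathcal R_1$ as a mean number of offspring.

**Lemma 4.** *Let $b_1=0$ and start the local process from its equilibrium. If the origin is vacant, put a type 1 individual there. Let $X_t$ be the number of type 1 individuals at time $t$. Then $r_1=\delta_1\mathbb E\int_0^\infty X_t\,dt$.*

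*Proof.* Let $u_t(\eta)=\mathbb P_\eta(\eta_t(0)=1)$ for the process with $b_1=0$. Counting chains of type 1 arrows gives $u_t\le e^{-\delta_1(1-k\kappa_1)t}$. Now let $\mu$ be the equilibrium for some $b_1>0$. Integrating $\mu(\mathcal Lu_t)=0$ over $t$ gives
$$\mu(\chi_1(0))=\delta_1b_1\int_0^\infty\sum_x\mu\big(v_x[u_t(\eta^{x,1})-u_t(\eta)]\big)\,dt,$$
where $\eta^{x,1}$ has type 1 at $x$. For a large constant $C$, the influence on $u_t$ of a site $x$ with $|x|\ge Ct$ is at most $e^{-|x|}$. So we may divide by $b_1$ and let $b_1\to0$ by dominated convergence. Translation invariance concludes. ∎

### 3.3. Large range approximation

Theorem 1 follows from Lemma 1, Corollary 1 and the next proposition, applied to each type in turn.

**Proposition 2.** *Let $\theta$ be small and $\mathcal R_1>1$. For $R$ large, type 1 satisfies (a) and (b) of Lemma 1.*

*Proof.* We represent long range births of type 1 by arrows, which each site emits at rate $\delta_1\lambda_1(1-\theta)$. We call them *propagules*. Long range births of type 2 are represented by marks at the target site $x$, of rate $\delta_2\lambda_2(1-\theta)$, carrying a uniform variable $U\in[0,\lambda_2(1-\theta)]$. Such a mark gives a birth if $x$ is vacant and $U\le B_t(x)$. Here $B_t(x)$ is $\lambda_2(1-\theta)$ times the proportion of type 2 in $x+\Lambda_R$. Keeping the marks with $U\le b$ constructs the local process with $b_2=b$.

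Fix $b'>b^*$, close enough to $b^*$ that $\lambda_1(1-\theta)r_1>1$ still holds at $b_2=b'$.

*Step 1: the resident.* We claim that there are $T_0$ and $m$ such that, for any $K$ and $T$,
$$B_t(x)\le b'\qquad\text{for all }x\in\Lambda_{KR},\ t\in[T_0,T],\tag{5}$$
on an event of probability tending to one as $R\to\infty$. This event depends only on the marks in $\Lambda_{(K+2m)R}\times[0,T]$, and (5) holds on it for any initial and outside configuration.

By (4), there is a finite sequence $\lambda_2(1-\theta)=b^{(0)}>\dots>b^{(m)}=b'$ with $\Phi(b^{(j)})<b^{(j+1)}$. Suppose $B\le b^{(j)}$ on some space-time box. Then the indicator of type 2 at $(x,t)$ is at most the value given by the one-type local process with $b_2=b^{(j)}$, run in $x+\Lambda_n$ from full occupation at time $t-n$, with occupied boundary.

These upper bounds form a field with finite range of dependence, whose mean tends to $\rho(b^{(j)})$ as $n\to\infty$. To cover all times, use a fine time grid and count as occupied any site which receives a type 2 birth mark or arrow before the next grid time. Hoeffding's inequality and a union bound then give $B\le b^{(j+1)}$ on a box which starts $n+1$ later and is narrower by $2R$. Induction proves the claim.

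*Step 2: local clusters.* To a propagule landing at $(y,t)$, attach the local process with $b_1=0$ and $b_2=b'$ in $y+\Lambda_n$. Start it at time $t-n$ with type 2 everywhere, keep its boundary of type 2, and put a type 1 at $(y,t)$ if this site is vacant. The *children* of the propagule are the propagules emitted by the type 1 sites of this process during $[t,t+n]$, of which we keep at most the first $n$.

By Lemma 4 and Fatou's lemma, we can fix $n$ such that the mean number of children is some $\mathfrak m>1$. Suppose that the propagule is emitted by a true type 1 individual and that (5) holds on the box concerned. By monotonicity, the type 1 sites of the attached process are then of type 1 in the true process.

*Step 3: spreading.* Let $\ell=R$, and let $\mathcal G$ be the set of configurations with at least $N$ individuals of type 1 in $\Lambda_R$. Choose $N$ of them. Independently and with a fixed positive probability, each has no death mark before $T_0+n+1$ and emits a propagule during $[T_0+n,T_0+n+1]$. Follow the first such propagule and its descendants for $g$ generations.

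The number of propagules involved is bounded independently of $R$. So, with probability tending to one, their boxes are disjoint and avoid the $N$ chosen sites. After dividing space by $R$, we obtain in the limit $N$ independent branching random walks. Their steps are uniform on $[-1,1]^d$ and independent of the birth times and family sizes.

Some unit interval $[T-1,T]$ carries a fraction at least $1/(gn+1)$ of the mean number of births in generation $g$. A propagule born in this interval leaves a type 1 at its landing site at time $T$ with a fixed positive probability. Consider either of the cubes $[-1,1]^d\pm(1,0,\dots,0)$. By the many-to-one formula and the local limit theorem, each family leaves there at time $T$ a mean number of such sites at least
$$c\,\mathfrak m^g\,g^{-d/2}/(gn+1),$$
uniformly in its starting point. Fix $g$ so that this exceeds 2.

These numbers are bounded by $n^g$. By Chebyshev's inequality, both cubes contain at least $N$ individuals of type 1 with probability $1-O(1/N)-o_R(1)$. Together with (5), this event depends on a box $\Lambda_{MR/2}$, where $M$ depends on $g$ and $m$ but not on $N$ or $R$. Choosing $N$ large and then $R$ large gives (b). Condition (a) is clear for large $R$. ∎

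## 4. Nearest neighbour dispersal

We take the rates of Theorem 2, write $\mathcal L$ for the generator, and set
$$\lambda=\varepsilon^{-21/10},\qquad u=1/\lambda,\qquad s=u\varepsilon^2,\qquad\tau=\varepsilon^{-1/2}.$$
The number $s$ will be the strength of selection. Constants may depend on $d$.

Write $\chi_x=\chi_1(x)$. Let $\Delta$ be the generator of the rate one simple random walk and $P_t=e^{t\Delta}$. Put $\langle\varphi,F\rangle=\sum_x\varphi_xF_x$ and
$$f=\chi+\Delta\chi,\qquad\Gamma_x=\frac{\Delta\chi_x}{1+\varepsilon f_x},\qquad m=P_\tau\chi .$$
So $f_x$ is the fraction of neighbours of type 1. For unit vectors $e$, let $\nabla_e\varphi_x=\varphi_{x+e}-\varphi_x$. We write $|\nabla\varphi|$ and $|\nabla^2\varphi|$ for the sums of the absolute values of the first and second differences.

Let $V_x$ be the number of vacant sites within distance 5 of $x$, and
$$Y_x=\mathbf 1_{\{V_x\ge1\}}+\lambda\mathbf 1_{\{V_x\ge2\}},\qquad Y'_x=uY_x+\lambda\mathbf 1_{\{V_x\ge3\}}.$$
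For $\varphi\in\ell^1$, the sign $\simeq$ means equality, for all $\eta$, up to a constant times
$$\varepsilon\|\nabla^2\varphi\|_1+\varepsilon^{1/20}\big(\sqrt s\,\|\nabla\varphi\|_1+s\|\varphi\|_1\big)+\langle\gamma*|\nabla\varphi|,Y\rangle+\langle\gamma*|\varphi|,Y'\rangle.\tag{6}$$
Here $\gamma\ge0$ does not depend on $\varphi$ or $\eta$, and $\sum_x(1+|x|)\gamma(x)$ is bounded uniformly in $\varepsilon$. Note that $u=\varepsilon^{1/20}\sqrt s$.

### 4.1. Reproductive value

For $x\sim z$, let $\alpha_{xz}$ be the mean of $\chi$ over the neighbours of $x$ other than $z$, and let $r_{xz}=(\alpha_{xz}+\alpha_{zx})/2$. Give the edge $\{x,z\}$ the value $\psi_{xz}$ equal to:

- the common value of $\chi$, if both ends are occupied by the same type;
- $1/(2+\varepsilon)$, if they are occupied by different types;
- the value of $\chi$ at the occupied end, if exactly one end is vacant;
- $(1+\varepsilon)r_{xz}/(1+\varepsilon r_{xz})$, if both ends are vacant.

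In words, an edge is credited to the individual who will die last, or to the first one to be born on it. We set $\psi_x=q\sum_{z\sim x}\psi_{xz}$. As in [2], this weight depends on the population and not only on the type. We will see that its total is harmonic up to events involving two vacancies.

We also fill each vacancy by its expected occupant:
$$\bar\chi_x=\chi_x+v_x\frac{(1+\varepsilon)f_x}{1+\varepsilon f_x}.$$
A birth at an isolated vacancy $x$ leaves $\bar\chi_x$ unchanged on average. When $x$ and its neighbours are occupied, a death at $x$ changes $\bar\chi_x$ at mean rate $(1+\varepsilon)\Gamma_x$. So for products over sets $A$ of bounded cardinality,
$$\mathcal L\bar\chi^A=(1+\varepsilon)\sum_{y\in A}\Gamma_y\,\chi^{A\setminus y}+O\Big(\sum_{y\in A}Y_y\Big).\tag{7}$$

Finally, let $\bar k=k/(k-1)$ and
$$\omega_{xz}=\bar kf_x+\chi_z-(1+\bar k)r_{xz},\qquad g_x=-2\,\Delta\chi_x\;q\sum_{z\sim x}r_{xz}\omega_{xz}.$$

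**Lemma 5.** *There is a local, translation covariant field $h_x=\frac12(\chi_x+f_x)+O(\varepsilon+\mathbf 1_{\{V_x\ge1\}})$ such that*
$$\mathcal L\langle\varphi,h\rangle\simeq\tfrac12\langle\Delta\varphi,\chi+f\rangle+\varepsilon^2\sum_e\langle\nabla_e\varphi,j^e\rangle+s\langle\varphi,g\rangle .$$
*Here $j^e_x$ is a bounded local function of $\chi$ which is odd under the reflection through $x$.*

*Proof.* We have $\langle\varphi,\psi\rangle=q\sum_{\{x,z\}}(\varphi_x+\varphi_z)\psi_{xz}$. Put $c=(1+\varepsilon)/(2+\varepsilon)$. There are three kinds of edges.

- If both ends are occupied, the effects of the two deaths cancel and $\mathcal L\psi_{xz}=0$.
- If both ends are vacant, the births cancel unless a third vacancy is nearby. So $\mathcal L\psi_{xz}=O(Y'_x)$.
- If $x$ is vacant and $z$ is occupied, then
$$\mathcal L\psi_{xz}=\lambda cq\sum_{y\sim x,\ y\text{ occupied}}(\chi_y-\chi_z)+(1+\varepsilon)\frac{r_{xz}-\chi_z}{1+\varepsilon r_{xz}}.$$

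The first term in the last display sums to zero over the occupied $z\sim x$. In that term we may thus replace $\varphi_x+\varphi_z$ by $\varphi_z-\varphi_x$. This gives $\mathcal L\langle\varphi,\psi\rangle\simeq\lambda\sum_xv_xW_x$, where $W_x=W_x^1+W_x^2$ and
$$W^1_x=cq\sum_{z\sim x}(\varphi_z-\varphi_x)(f_x-\chi_z),\qquad W_x^2=u(1+\varepsilon)\,q\sum_{z\sim x}(\varphi_x+\varphi_z)\frac{r_{xz}-\chi_z}{1+\varepsilon r_{xz}}.$$
The quantity $W_x$ does not depend on $\eta(x)$ and is $O(|\nabla\varphi|_x+u|\varphi_x|)$. An isolated vacancy is filled at rate $\lambda(1+\varepsilon f_x)$, and an occupied site is vacated at rate $1+\varepsilon\chi_x$. Therefore
$$\mathcal L\Big(\langle\varphi,\psi\rangle+\sum_x\frac{v_xW_x}{1+\varepsilon f_x}\Big)\simeq\sum_x\frac{1+\varepsilon\chi_x}{1+\varepsilon f_x}\,W_x=\sum_x(1-\varepsilon\Gamma_x)W_x .$$

*The term $W^1$.* Summation by parts gives $\sum_xW^1_x=c\langle\Delta\varphi,\chi+f\rangle$, and $c=\frac12+O(\varepsilon)$. Since $\nabla_e\varphi+\nabla_{-e}\varphi$ is a second difference,
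$$-\varepsilon\sum_x\Gamma_xW_x^1\simeq\frac{\varepsilon cq}2\sum_{e,x}\nabla_e\varphi_x\,(\chi_{x+e}-\chi_{x-e})\,\Gamma_x .$$
Write $\Gamma=\Delta\chi-\varepsilon f\Gamma$. The second part gives $j^e_x=-\frac{cq}2(\chi_{x+e}-\chi_{x-e})f_x\Gamma_x$.

For the first part, let $C(z)=\sum_x\nabla_e\varphi_x\,\chi_x\chi_{x+z}$. Shifting $x$ by a bounded amount costs $O(\|\nabla^2\varphi\|_1)$. Up to this error $C$ is even, and the sum over $x$ equals
$$q\sum_{e'}\big[C(e'-e)-C(e'+e)-C(e)+C(-e)\big].$$
This vanishes for even $C$. So the first part is $\simeq0$.

*The term $W^2$.* In $\sum_xW^2_x$, the factor $(\varphi_x+\varphi_z)/(1+\varepsilon r_{xz})$ is symmetric in $x$ and $z$. Moreover $r_{xz}-\frac12(\chi_x+\chi_z)=\frac{\bar k}2(\Delta\chi_x+\Delta\chi_z)$. So in this sum we may replace $r_{xz}-\chi_z$ by $\bar k\Delta\chi_x=\bar k(1+\varepsilon f_x)\Gamma_x$. This yields
$$\sum_x(1-\varepsilon\Gamma_x)W_x^2=u(1+\varepsilon)\sum_x\Gamma_x\,q\sum_{z\sim x}(\varphi_x+\varphi_z)\Big(\bar k+\frac{\varepsilon\omega_{xz}}{1+\varepsilon r_{xz}}\Big).$$
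We can write $q\sum_z\omega_{xz}=\sum_yK(y-x)\chi_y$, with $K$ even, finitely supported and $K(0)=0$. Hence the last sum is
$$\simeq2u(1+\varepsilon)\sum_x\varphi_x\Gamma_x\Big(\bar k+\varepsilon\sum_yK(y-x)\chi_y\Big)+s\langle\varphi,g\rangle.$$
By (7) and the symmetry of $K$, the first term is $\simeq2u\,\mathcal L\Xi$, where
$$\Xi=\sum_x\varphi_x\bar\chi_x\Big(\bar k+\frac\varepsilon2\sum_yK(y-x)\bar\chi_y\Big).$$
It remains to define $h$ by $\langle\varphi,h\rangle=\langle\varphi,\psi\rangle+\sum_xv_xW_x/(1+\varepsilon f_x)-2u\,\Xi$. ∎

### 4.2. Averaging

Let $\mathsf V_t$ be the semigroup of the voter model. By duality [17, Ch. V], $\mathsf V_t\chi^A=\mathbb E\chi^{A_t}$, where $A_t$ is a system of coalescing walks started from $A$. The equilibrium of density $\rho$ is given by $[\chi^A]_\rho=\mathbb E\rho^{|A_\infty|}$. We use the standard bounds [16] on the kernel of $P_t$: it is at most $Ct^{-d/2}$, and its differences of order $j$ have $\ell^1$ norm at most $Ct^{-j/2}$.

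**Lemma 6.** *We have $[j_0^e]_\rho=0$ and $[g_0]_\rho=F(\rho)$, where $F(\rho)=\Theta\rho(1-\rho)(1-2\rho)$.*

*Proof.* The first claim follows by reflection. For the second, let $S(x;y,z)=\Delta_xN(x,y,z)$. The probability that two walks coalesce is harmonic off the diagonal. Inclusion-exclusion then gives, for $y,z\neq0$,
$$[\Delta\chi_0\,\chi_y\chi_z]_\rho=\tfrac12\rho(1-\rho)(1-2\rho)\,S(0;y,z).$$
Moreover $S(x;y,y)=0$, and $S(x;y,z)+S(y;z,x)+S(z;x,y)=0$ for distinct points.

Let $t_0$ be the mean of $S(0;y,z)$ over distinct neighbours $y,z$ of $0$. Let $t_1$ be its mean over non-backtracking paths $y\sim0\sim x\sim z$. By the cyclic relation, the mean over non-backtracking paths $0\sim y\sim z$ is $-t_0/2$. For the same reason, the mean is zero when $0,y,z$ are distinct neighbours of one site. With $\alpha=\alpha_{0z}$ and $\beta=\alpha_{z0}$,
$$-r_{0z}\omega_{0z}=\frac{\bar k-1}4\alpha^2+\frac{\bar k+1}4\beta^2+\frac{\bar k}2\alpha\beta-\frac{\bar k}2\chi_z(\alpha+\beta).$$
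Hence $[g_0]_\rho=\rho(1-\rho)(1-2\rho)\Theta'$, with
$$\Theta'=-\frac{1+(k-1)^{-2}}4\,t_0+\frac{\bar k}2\,t_1 .$$

Let $D=n_0-n_1$, so that $t_0=-\bar kD$. Set $n_2=\mathbb EN(0,e_1,e_2+e_3)$ and $n_3=\mathbb EN(e_4,e_1,e_2+e_3)$. The total Laplacian of $N$ in its three variables vanishes at distinct points, and equals $2\mathbb EN(x+e_1,x,z)$ at $(x,x,z)$. Averaging it at $(0,e_1,e_2)$ and at $(e_1,e_2,e_3)$ gives
$$n_1+2n_2-3n_0=2qn_0,\qquad n_3-n_1=2qn_2 .$$
Distinguishing the cases $e_3=-e_2$ and $e_1=e_2$, we also have
$$n_3-n_2=\mathbb ES(0;e_1,e_2+e_3)=qn_0-\tfrac12q(1-q)t_0+(1-q)^2t_1 .$$
These three relations give $(1-q)^2t_1=2q^2n_0-\frac12(3-q)D$. Substituting, $\Theta'=\Theta$. ∎

**Proposition 3.** *There is a translation covariant field $H_x=\frac12(\chi_x+f_x)+O(\varepsilon+\mathbf 1_{\{V_x\ge1\}})$ such that*
$$\mathcal L\langle\varphi,H\rangle\simeq\langle\Delta\varphi,H\rangle+s\langle\varphi,F(m)\rangle .$$
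*Changing $\eta(y)$ changes $H_x$ by at most $C\gamma(x-y)$, with $\gamma$ as in (6).*

*Proof.* Let $w$ be $g_0$ or $j^e_0$, written as a multilinear polynomial in $\chi$. We first show that, uniformly in $\chi$,
$$\mathsf V_\tau w=[w]_{m(0)}+O(\tau^{-1/4}).\tag{8}$$
Since $d\ge3$, two walks meet after time $\sqrt\tau$ with probability $O(\tau^{-1/4})$. Up to this error, $\mathsf V_\tau\chi^A$ is the expectation of $\prod_{y\in A_{\sqrt\tau}}P_{\tau-\sqrt\tau}\chi(y)$. Each factor equals $m(0)+O((1+|y|)/\sqrt\tau)$, and $\mathbb E|y|=O(\tau^{1/4})$. This proves (8).

By duality, $\mathsf V_tw$ is a combination of monomials of bounded degree, with coefficients bounded in $\ell^1$. Replace $\chi$ by $\bar\chi$ in these monomials and integrate over $t\in[0,\tau]$. This defines a function $\widetilde w=O(\tau)$. Since $(1+\varepsilon)\Gamma=\Delta\chi+O(\varepsilon)$, (7) gives
$$\mathcal L\widetilde w=\mathsf V_\tau w-w+O\Big(\varepsilon\tau+\sum_y\gamma'(y)Y_y\Big),$$
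where $\gamma'$ has mass $O(\tau)$ and first moment $O(\tau^2)$. Define
$$\langle\varphi,H\rangle=\langle\varphi,h\rangle+s\langle\varphi,\widetilde g\rangle+\varepsilon^2\sum_e\langle\nabla_e\varphi,\widetilde{j^e}\rangle .$$
We have $\varepsilon^2\tau^2\le1$ and $\varepsilon^2\tau^{-1/4}\le\varepsilon^{1/20}\sqrt s$. So all the new errors are of the form (6), and Lemmas 5 and 6 conclude. The same bounds on $\gamma'$ give the last claim. ∎

### 4.3. Reaction diffusion approximation

Fix $t_*>0$ and set
$$T=t_*/s,\qquad\ell=\lfloor s^{-1/2}\rfloor,\qquad L=\lfloor\varepsilon^{-10}\rfloor,\qquad n=\lceil\log\lambda\rceil .$$
An event is *negligible* if its probability is $O(\varepsilon^K)$ for every $K$, uniformly in the initial configuration. A configuration is *filled* on a set if every cube $z+\Lambda_n$ centred in this set has at most $n$ vacant sites. We cut $[0,T]$ into steps of equal length $\vartheta\in[n^5u,2n^5u]$.

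**Lemma 7.** *Let $\eta_0$ be filled on $\Lambda_L$. Outside a negligible event, $\eta_T$ is filled on $\Lambda_{L+\ell}$. Moreover, in each step, every cube centred in $\Lambda_L$ is fully occupied at some time, and at most $2n$ of its sites are ever vacant.*

*Proof.* Cut each step into $n^3$ equal intervals. Outside a negligible event, each cube centred in $\Lambda_{3L/2}$ has at most $n$ death marks per step. Also, each oriented edge of $\Lambda_{2L}$ carries in each interval an arrow usable by both types.

Suppose a cube starts a step with more than $n$ occupied sites. One of these sites has no death mark during the step. There are also $2dn$ consecutive intervals with no death mark in the cube, and the cube is completely filled during them. So it ends the step with at most $n$ vacancies. Adjacent cubes overlap, so the filled region grows by one site per step. Since $T/\vartheta\ge\ell$, the lemma follows. ∎

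**Proposition 4.** *Let $\eta_0$ be filled on $\Lambda_L$, let $m_t=P_\tau\chi(\eta_t)$, and let $U$ solve*
$$\partial_tU=\Delta U+sF(U),\qquad U_0=m_0 .$$
*Outside a negligible event, $|m_T-U_T|\le o(1)$ on $\Lambda_{L/4}$, where $o(1)$ is deterministic and does not depend on $\eta_0$.*

*Proof.* Fix $x\in\Lambda_{L/2}$ and a multiple $t\le T$ of $\vartheta$. Apply Dynkin's formula on $[\vartheta,t]$ to $\langle\varphi_r,H(\eta_r)\rangle$, with $\varphi_r=P_{\tau+t-r}(x,\cdot)$. By Proposition 3,
$$P_\tau H(\eta_t)(x)=P_{\tau+t-\vartheta}H(\eta_\vartheta)(x)+s\int_\vartheta^tP_{\tau+t-r}F(m_r)(x)\,dr+\mathcal E+\mathcal M .$$
Here $\mathcal E$ is the time integral of an error (6), and $\mathcal M$ is the terminal value of a martingale.

The deterministic terms of (6) contribute $O(\varepsilon\log T+\varepsilon^{1/20})$. Since $Y,Y'\le3\lambda$, the sites outside $\Lambda_{L-5}$ contribute $O(\lambda T^{3/2}/L)=o(1)$.

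By Lemma 7, a site of $\Lambda_L$ which is vacant at time $r\ge\vartheta$ has a death mark in $[r-2\vartheta,r]$. We bound $Y$, $Y'$ and $\lambda v$ by their values when all such sites are declared vacant. These bounds have means $O(n^{10}u)$, $O(n^{15}u^2)$ and $O(n^5)$, and they have bounded range of dependence in sites and steps.

All the weights are $O(\tau^{-3/2})=O(\varepsilon^{3/4})$, so one site in one step contributes at most $\varepsilon^{1/2}$ to any of the integrals. Split the terms into a bounded number of independent families. By Chernoff's bound, each integral is at most twice its mean plus $\varepsilon^{1/4}$, outside a negligible event. Hence
$$|\mathcal E|\le C\big(n^{10}u\sqrt T+n^{15}u^2T\big)+o(1)=o(1).$$

The jumps of the martingale are $O(\varepsilon^{3/4})$. In the same way, its predictable bracket is at most
$$C\int_\vartheta^t\sum_y(1+\lambda v_y)\,(\gamma*\varphi_r)_y^2\,dr\le Cn^5\tau^{-1/2}\le\varepsilon^{1/5}$$
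outside a negligible event. Freedman's inequality [13] states that a martingale with jumps at most $b$ exceeds $z$, with bracket at most $w$, with probability at most $\exp(-z^2/(2w+2bz))$. So $|\mathcal M|\le\varepsilon^{1/20}$ outside a negligible event. There are only polynomially many pairs $(x,t)$, so these bounds hold for all of them together.

A set with $O(n)$ points per cube has mass $o(1)$ under $P_r(x,\cdot)$ for $\tau\le r\le2T$. By Lemma 7, we may therefore replace $H$ by $\chi$ in Dynkin's formula, and $m$ varies by $o(1)$ during a step. Also $\|P_{\tau+r}-P_r\|_1\le C\min(1,\tau/r)$. We get, uniformly on $\Lambda_{L/2}\times[0,T]$,
$$m_t=P_tm_0+s\int_0^tP_{t-r}F(m_r)\,dr+o(1).$$
Outside $\Lambda_{L/2}$ the error is bounded. Subtract the same equation for $U$ and iterate as in Gronwall's lemma. On $\Lambda_{L/4}$, this gives $|m_T-U_T|\le e^{Ct_*}(o(1)+C\sqrt T/L)$. ∎

*Proof of Theorem 2, first part.* Assume $\Theta>0$. Then $F(\rho)\ge\Theta\rho/4$ on $[0,1/4]$. There are constants $0<c_1\le C_1$ such that $P_{t/s}\mathbf 1_{\Lambda_\ell}\le C_1(1+t)^{-d/2}$ everywhere, and $P_{t/s}\mathbf 1_{\Lambda_\ell}\ge c_1(1+t)^{-d/2}$ on $\Lambda_{2\ell}$ for $t\ge1$.

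Let $\alpha=c_1/(12C_1)$ and $\zeta(t)=e^{\Theta t/4}(1+t)^{-d/2}$. Choose $t_*\ge1$ such that $\zeta(t_*)=\max_{[0,t_*]}\zeta$ and $4C_1\zeta(t_*)\ge1/\alpha$. The function
$$\frac{e^{\Theta st/4}}{4C_1\zeta(t_*)}\,P_t\mathbf 1_{\Lambda_\ell}$$
stays below $1/4$ on $[0,T]$, so it is a subsolution. It starts below $\alpha\mathbf 1_{\Lambda_\ell}$ and ends above $3\alpha$ on $\Lambda_{2\ell}$. The same comparison applies to $1-U$. Thus, if $U_0\in[\alpha,1-\alpha]$ on $\Lambda_\ell$, then $U_T\in[3\alpha,1-3\alpha]$ on $\Lambda_{2\ell}$.

Let $\hat m(x)=\sum_{y\in x+\Lambda_\ell}P_\tau(x,y)\chi_y$, which equals $m(x)+o(1)$. Let $\mathcal G$ be the set of configurations which are filled on $\Lambda_L$ and satisfy $\hat m\in[2\alpha,1-2\alpha]$ on $\Lambda_\ell$. Such configurations contain both types in $\Lambda_{2\ell}$. By Hoeffding's inequality, the complement of $\mathcal G$ is negligible under the fair product law.

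If $\eta_0\in\mathcal G$, then Lemma 7 and Proposition 4 put $\eta_T$ in both translates of $\mathcal G$, outside a negligible event. Since $\lambda T=o(L)$, the event that a chain of arrows joins the boundary of $\Lambda_{2L}$ to $\Lambda_{3L/2}$ before time $T$ is also negligible. When there is no such chain, the evolution in $\Lambda_{3L/2}$ does not depend on what happens outside $\Lambda_{2L}$. So Lemma 1 applies with $M=\lceil5L/\ell\rceil$, because $M$ is polynomial in $1/\varepsilon$ and $\pi$ is negligible. ∎

### 4.4. High dimension

*Proof of Theorem 2, second part.* We show that $n_0\to1$ and $n_0-n_1\le(\frac43+o(1))q^2$ as $d\to\infty$. This gives $\liminf k^2\Theta\ge1/3$.

Let $w(z)$ be the probability that walks from $0$ and $z$ coalesce. Let $\Pi(x,y,z)$ be the probability that three coalescing walks all merge. Then
$$N(x,y,z)=1-w(x-y)-w(y-z)-w(x-z)+2\Pi(x,y,z).$$
Since $\mathbb Ew(e_1-e_2)=w(e_1)$, we get
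$$n_0-n_1=2\,\mathbb E\big[\Pi(0,e_1,e_2)-\Pi(e_3,e_1,e_2)\big].$$
The total Laplacian of $-\Pi$ is the sum over the three pairs of $\mathbf 1_{\{x=y\}}\varrho(z-x)$, where $\varrho(z)=1-w(e_1)-\mathbb EN(0,e_1,z)$. We have $\varrho(0)=1-w(e_1)$, and $0\le\varrho(z)\le2w(z)$ for $z\ne0$.

Let $(\xi_1,\xi_2,\xi_3)$ be uniform on the torus subject to $\xi_1+\xi_2+\xi_3=0$. Put $a_i=\hat p(\xi_i)$, and let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric polynomials of the $a_i$. The function $\Pi$ tends to zero along three independent walks, so it is the potential of the source above. Fourier inversion and symmetrization give
$$n_0-n_1=2\,\mathbb E\big[\hat\varrho(\xi_1)X\big],\qquad X=\frac{\sigma_2-3\sigma_3}{3-\sigma_1}.$$

Each $a_i$ is an average of $d$ independent centred bounded variables, so it is $O(q^{1/2})$ in every $L^r$. Also $X$ is a convex combination of the products $a_ia_j$, with weights proportional to $1-a_l$. So $X=O(q)$ in every $L^r$. Iterating the identity $X=\sigma_2/3-\sigma_3+\sigma_1X/3$ gives, in $L^2$,
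$$X=\frac{\sigma_2}3+\Big(\frac{\sigma_1\sigma_2}9-\sigma_3\Big)+\Big(\frac{\sigma_1^2\sigma_2}{27}-\frac{\sigma_1\sigma_3}3\Big)+O(q^{5/2}).$$
The $a_i$ are pairwise independent, $\mathbb Ea_1a_2a_3=\mathbb Ea_1^2a_2^2=q^2$, and $\mathbb Ea_1^2a_2a_3=0$ by parity. Hence
$$\mathbb EX=-\tfrac49q^2+O(q^{5/2}),\qquad\mathbb E[a_1X]=\mathbb EX+q^2=\tfrac59q^2+O(q^{5/2}).$$

For $d\ge9$, Jensen's inequality bounds $\mathbb E(1-a_1)^{-4}$ by its finite value in dimension 9. Since $w\le\sum_jp^{*j}$, it follows that
$$w(e_1)\le q+\mathbb E\frac{a_1^3}{1-a_1}=q+O(q^{3/2}),\qquad\big\|w\mathbf 1_{\{|z|_1\ge2\}}\big\|_2\le\Big\|\frac{a_1^2}{1-a_1}\Big\|_2=O(q).$$
In particular $n_0\ge1-3w(e_1)\to1$.

Write $\hat\varrho=\varrho(0)+k\varrho(e_1)\hat p+\hat\varrho'$, with $\varrho'$ supported on $\{|z|_1\ge2\}$. We have $\mathbb E[\sigma_2\mid\xi_1]=qa_1$, which is orthogonal to $\hat\varrho'(\xi_1)$. So the contribution of $\varrho'$ is $O(q^{5/2})$. Finally $\varrho(0)\to1$ and $k\varrho(e_1)\le2+o(1)$, so that
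$$n_0-n_1\le2\Big(-\frac49+\frac{10}9+o(1)\Big)q^2=\Big(\frac43+o(1)\Big)q^2.\qquad∎$$

The two approaches are consistent. For $a=1+\varepsilon$ with $\varepsilon$ small, $\lambda\varepsilon$ large and $k$ large, $G_\lambda(a)$ is close to $\varepsilon^2/(3k^2\lambda)$. This is the lower bound just obtained for the invasion rate $s\Theta$.
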